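\documentclass[10pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[a4paper,hmargin=3cm,vmargin=3.2cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem{observation}[equation]{Observation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Riem}{\mathcal{R}}
\newcommand{\fp}{\mathfrak{p}}
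\newcommand{\fq}{\mathfrak{q}}
\newcommand{\sw}{\operatorname{sw}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Pin}{\mathrm{Pin}}

\title[Positive scalar curvature on the four-sphere]{The space of positive scalar curvature metrics on the four-sphere is disconnected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The index difference of two metrics of positive scalar curvature on $S^4$ lies in the trivial group. We prove that the space of such metrics is nevertheless disconnected. More precisely, we construct a smooth involution $f$ of the standard four-sphere such that no metric $g$ of positive scalar curvature is isotopic to $f^*g$. It follows that there are two round metrics on $S^4$ which are concordant but not isotopic, and that $f$ is not smoothly isotopic to the identity. The invariant we use is a nonlinear index difference with values in $\bZ/2$. In essence, we prove a fixed point formula which computes it by counting real Seiberg--Witten monopoles.
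\end{abstract}

\maketitle

\section{Introduction}

\subsection{Beyond the index difference}

Let $M$ be a closed spin manifold of dimension $d$ and let $\Riem^+(M)$ be its space of metrics of positive scalar curvature. Two such metrics are \emph{isotopic} if they lie in the same path component of $\Riem^+(M)$. They are \emph{concordant} if they are the ends of a metric of positive scalar curvature on $M\times[0,1]$ which is a product near the boundary.

The basic means of telling two metrics apart is their \emph{index difference} in $KO^{-d-1}(*)$. Hitchin \cite{Hit} defined it by a path of Dirac operators on $M$, Gromov and Lawson \cite{GL} by one Dirac operator on the cylinder, and Ebert \cite{Eb} proved that the two definitions agree, also in families. For $d\geq 6$, the index difference is nonzero on each homotopy group of $\Riem^+(M)$ for which its target is nonzero \cite{BERW}. One would like to know whether, at least on spheres, it tells the whole story.

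In dimension three it does, because $\Riem^+(S^3)$ is contractible \cite{BK}. In dimension four, the target $KO^{-5}(*)$ is zero, and the question is whether $\Riem^+(S^4)$ is connected. Ruberman \cite{Rub} found simply connected four-manifolds with disconnected $\Riem^+$; see also \cite{AR}. His method uses the second homology of the manifold, and the case of the sphere has remained open. We settle it.

\begin{MainThm}\label{thm:A}
There is an orientation-preserving smooth involution $f$ of the standard sphere $S^4$, whose fixed set is a $2$-sphere, such that $g$ and $f^*g$ are not isotopic for any $g\in\Riem^+(S^4)$. In particular, $\Riem^+(S^4)$ is disconnected.
\end{MainThm}

Taking $g$ to be the round metric $g_\circ$ has the following consequences.

\begin{MainThm}\label{thm:B}\mbox{}
\begin{enumerate}
\item The round metrics $g_\circ$ and $f^*g_\circ$ are concordant, but not isotopic.
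\item The spaces of metrics on $S^4$ with positive Ricci curvature and with positive sectional curvature are disconnected.
\item There is a homomorphism $\pi_0(\Diff^+(S^4))\to\bZ/2$ which is nonzero on $f$, and hence split surjective. In particular, $O(5)\to\Diff(S^4)$ is not surjective on $\pi_0$.
\end{enumerate}
\end{MainThm}

Watanabe \cite{Wat} disproved the four-dimensional Smale conjecture by means of higher homotopy groups. Gabai, Gay and Hartman \cite{GGH} have announced a proof, by pseudo-isotopy theory, that $\pi_0(\Diff^+(S^4))\neq0$. Our argument is independent of theirs, and Theorem \ref{thm:A} does not follow from the existence of an exotic diffeomorphism. Since our metrics are isometric to each other, we say nothing about the connectivity of the moduli space $\Riem^+(S^4)/\Diff(S^4)$.

\subsection{A fixed point formula}

Let us describe the proof. Following Hitchin, we join $g_0,g_1\in\Riem^+(S^4)$ by a path of arbitrary metrics. Following Ruberman, we replace the Dirac equation along the path by the Seiberg--Witten equations. These are equivariant for the group $\Pin(2)=S^1\cup jS^1$, and after a generic perturbation, the irreducible solutions along the path form finitely many orbits. The parity of their number is an invariant
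\[
\sw(g_0,g_1)\in\bZ/2,
\]
which is zero if $g_0$ and $g_1$ are isotopic. The difficulty is to find a case where it is not zero.

Suppose that $g_1=f^*g_0$ for an involution $f$ whose lift $\tilde f$ to the spinor bundle satisfies $\tilde f^2=-1$. For an $f$-invariant metric, call a solution $x$ \emph{real} if $\tilde fx=jx$. The real equations have index zero. The group generated by $j$ acts freely on their irreducible solutions, and we let $\nu(X,f)\in\bZ/2$ be the parity of the number of orbits.

\begin{MainThm}\label{thm:C}
Let $f$ be an involution of a homotopy $4$-sphere $X$ with $\tilde f^2=-1$. Then $\sw(g,f^*g)=\nu(X,f)$ for each $g\in\Riem^+(X)$.
\end{MainThm}

The reason is that the full equations are obstructed at a real solution, and that the symmetry reverses the one-dimensional obstruction space. Therefore each real solution must show up on the way from a perturbation to its image under $f$.

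The advantage of $\nu$ over $\sw$ is that it can be computed on other manifolds. It is unchanged by equivariant surgery on a circle, and we show that it equals $1$ on $\Sigma(2,3,7)\times S^1$ for an involution which reverses the Seifert fibres. It remains to choose the circle so that the surgery gives the \emph{standard} sphere. For this we write $\Sigma(2,3,7)$ as a surgery on the figure-eight knot. The resulting manifold turns out to be the Gluck twist of the roll-spun figure-eight knot, which is $S^4$ by a theorem of Naylor and Schwartz \cite{NS}.

Several ingredients are due to others. For $g_1=f^*g_0$, the invariant $\sw$ is a piece of the $\Pin(2)$-equivariant family version of the Bauer--Furuta invariant \cite{BF}. Lin and Mukherjee \cite{LM} studied these invariants on $S^4$ and showed that the $S^1$-equivariant one vanishes. This does not affect $\sw$, which counts pairs of $S^1$-orbits with opposite signs.

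Real Seiberg--Witten theory goes back to Tian and Wang \cite{TW}; see also \cite{KMT}. The work closest to ours is that of Miyazawa \cite{Miy}. He defined an odd integer, the degree, for such involutions, and $\nu$ records whether it is $\pm1$ or $\pm3$ modulo $8$. He obtained the value $3$ for branched covers of twist-roll spun knots; these covers also arise from $\Sigma(2,3,7)\times S^1$, by surgery on other circles, and are studied further in \cite{HKM}. The action of the symmetries of the figure-eight knot on the Floer homology of $\Sigma(2,3,7)$ appears in \cite{DHM}. What is new here, to our knowledge, is Theorem \ref{thm:C} and the example on the standard sphere.

\subsection{Overview of the paper}

Section \ref{sec:prelim} fixes the analytical setting and defines $\sw$ and $\nu$. Section \ref{sec:analysis} contains the three results on these invariants: the fixed point formula (\ref{sec:fixed}), surgery invariance (\ref{sec:surgery}) and the computation on $\Sigma(2,3,7)\times S^1$ (\ref{sec:product}). In Section \ref{sec:proof}, we construct the involution and finish the proof. Apart from standard elliptic theory and three-manifold topology, we quote two results, which are stated as Theorems \ref{thm:MOY} and \ref{thm:NS}.

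\section{Preliminaries on the monopole map}\label{sec:prelim}

\subsection{The monopole map and its symmetries}

Let $X$ be a closed connected spin $4$-manifold with a metric $g$. The spinor bundles $S^\pm$ are left quaternionic line bundles. Clifford multiplication by real forms and the Dirac operator $D:\Gamma(S^+)\to\Gamma(S^-)$ are $\bH$-linear. We use $i\in\bH$ as the complex structure. The group $G:=\Pin(2)=S^1\cup jS^1\subset\bH$ acts on spinors by scalar multiplication and on imaginary forms through $G/S^1=\{\pm1\}$. Put
\[
\cV=\cU\oplus\cS:=L^2_5(iT^*X)\oplus L^2_5(S^+),\qquad
\cV':=L^2_4(i\bR)/i\bR\oplus L^2_4(i\Lambda^+)\oplus L^2_4(S^-).
\]
A point $x=(a,\psi)\in\cV$ is \emph{irreducible} if $\psi\neq0$, and $G$ acts freely on the irreducible points. Let $q(\psi)$ be the imaginary self-dual form which acts on $S^+$ as the traceless part of $\psi\psi^*$. For a smooth $\bH$-linear bundle map $B:S^+\to S^-$, the \emph{monopole map} is the smooth $G$-equivariant map
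\[
\Phi_{g,B}:\cV\to\cV',\qquad (a,\psi)\mapsto\bigl(d^*a,\;d^+a-q(\psi),\;(D+B)\psi+a\cdot\psi\bigr).
\]
The term $B$ will be nonzero only in Section \ref{sec:product}. With $\nabla_a=\nabla+a$ and $D_a=D+a\cdot$, the Weitzenb\"ock formula reads
\begin{equation}\label{eq:weitz}
D_a^*D_a\psi=\nabla_a^*\nabla_a\psi+\tfrac14\scal\,\psi+d^+a\cdot\psi,
\end{equation}
and we have $\langle q(\psi)\cdot\psi,\psi\rangle=\frac12|\psi|^4$. When $g$ varies, we identify the bundles of forms and spinors by the canonical isometries of \cite{BG}. These commute with $G$ and are natural under spin diffeomorphisms.

\begin{definition}
An \emph{admissible involution} of $X$ is an orientation-preserving smooth involution $f$, together with a lift $\tilde f$ to the spin structure, such that $\tilde f^2=-1$ and $f$ acts trivially on $H^*(X;\bR)$. We also require that the signature of $X$ is zero.
\end{definition}

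If $g$ and $B$ are invariant, then $\tilde f$ acts on $\cV$ and $\cV'$, commuting with $G$ and with $\Phi_{g,B}$. The operator $I:=j^{-1}\tilde f$ is an involution. We call its fixed vectors \emph{real} and its $(-1)$-eigenvectors \emph{anti-real}. A form $a$ is real if and only if $f^*a=-a$. On spinors, $I$ is complex antilinear and commutes with $j$.

\begin{assumption}\label{ass}
We treat the following two situations simultaneously.
\begin{itemize}
\item[(Q)] $X$ is a homotopy $4$-sphere. We put $\Gamma:=G$ and $\bK:=\bH$.
\item[(R)] $X$ has an admissible involution, $g$ and $B$ are invariant, and $\cV$, $\cV'$ are replaced by their real subspaces. We put $\Gamma:=\langle j\rangle\cong\bZ/4$ and $\bK:=\bR[j]\cong\bC$.
\end{itemize}
\end{assumption}

In both situations, $\Gamma$ acts freely on the irreducible points, and $d^*+d^+$ is an isomorphism between the spaces of forms. Moreover, $D+B$ is $\bK$-linear of index zero. In situation (R), this holds because $\cS=\cS^I\oplus i\cS^I$, so that the real index on $\cS^I$ is the complex index on $\cS$, which is $-\operatorname{sign}(X)/8$. Hence the monopole map is Fredholm of index zero.

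\subsection{Compactness and transversality}

\begin{definition}
A \emph{perturbation} is a $\Gamma$-equivariant map of the form $\kappa(x)=\sum_{r=1}^nh_r(x)v_r$ which vanishes on $\cU$. Here the $h_r$ are bounded smooth real functions and the $v_r\in\cV'$ are smooth sections. A \emph{datum} is a triple $\fp=(g,B,\kappa)$, and we write $\Phi_\fp:=\Phi_{g,B}+\kappa$. In a \emph{family} of data over a compact manifold $T$, the objects $g,B,h_r,v_r$ depend smoothly on $u\in T$, and the $h_r$ are uniformly bounded.
\end{definition}

\begin{lemma}\label{lem:compact}
For a family of data over $T$, the set $\{(u,x)\in T\times\cV\mid\Phi_{\fp_u}(x)=0\}$ is compact.
\end{lemma}

\begin{proof}
This is the argument of \cite[\S3]{BF}. A zero $(a,\psi)$ is smooth by elliptic regularity. The sections $d^*a$, $d^+a-q(\psi)$ and $D_a\psi+B\psi$ are uniformly bounded, with all derivatives. So \eqref{eq:weitz} gives, with $\Delta=d^*d$,
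\begin{equation}\label{eq:pointwise}
\tfrac12\Delta|\psi|^2+|\nabla_a\psi|^2+\tfrac14\scal|\psi|^2+\tfrac12|\psi|^4
\leq C\bigl(|\nabla_a\psi|+|\psi|+|a|+1\bigr)|\psi|.
\end{equation}
The right-hand side can be replaced by $0$ outside the supports of $B$ and the $v_r$. Let $m:=\sup|\psi|$. At a maximum of $|\psi|$, we obtain
\begin{equation}\label{eq:max}
m^4\leq C\bigl(m^2+(1+\|a\|_{C^0})\,m\bigr).
\end{equation}
As $d^*+d^+$ is injective, the $L^p$-estimate for $p>4$ shows that $\|a\|_{C^0}\leq C(1+m^2)$. Hence $m$ and $\|a\|_{C^0}$ are bounded. Elliptic bootstrapping bounds $(a,\psi)$ in $L^2_6$, and Rellich's lemma finishes the proof.
\end{proof}

The origin is the only zero of $\Phi_\fp$ in $\cU$. By equivariance, the derivative there is the direct sum of $d^*+d^+$ and a $\bK$-linear operator $D_\fp$, which differs from $D+B$ by an operator of finite rank.

\begin{definition}
A family of data is \emph{regular} if
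\begin{enumerate}
\item $D_{\fp_u}$ is invertible for all $u\in T$, and
\item the map $(u,x)\mapsto\Phi_{\fp_u}(x)$ is a submersion at each irreducible zero.
\end{enumerate}
The parameter space will be a cube. We assume that families are constant in the normal direction near each face, which can be achieved by reparametrization.
\end{definition}

Condition (1) implies that the origin is an isolated zero, so that the irreducible zeros form a compact set. For a regular family, the quotient $\cM$ of this set by $\Gamma$ is therefore a compact manifold of dimension $\dim T-\dim\Gamma$, whose boundary lies over $\partial T$.

We record how perturbations are produced. This will also be used for a group larger than $G$.

\begin{observation}\label{obs:slice}
Let a compact group $\Gamma'$ be one of the symmetry groups under consideration, and let $x$ be an irreducible point with stabilizer $H$. A small neighbourhood of the orbit of $x$ is $\Gamma'\times_HU$, where the \emph{slice} $U$ is a ball around $x$ in the orthogonal complement to the orbit. Any bounded smooth $H$-equivariant map from $U$ to a finite-dimensional space of smooth sections which vanishes near $\partial U$ extends to a $\Gamma'$-equivariant perturbation. In particular, $\kappa(x)$ can be any smooth section in $(\cV')^H$.

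Now let $Z$ be a compact set of irreducible zeros with stabilizer $H$. Smooth sections are dense in $(\cV')^H$. Hence finitely many such perturbations span the cokernel of the derivative of $\Phi_\fp:\cV^H\to(\cV')^H$ at all points of $Z$. By Sard's theorem, adding a generic small linear combination of them makes $0$ a regular value of this map near $Z$.
\end{observation}

\begin{lemma}\label{lem:transv}
Let $T=[0,1]^n$ with $n<\dim_\bR\bK$. A family of data over $T$ which is regular over $\partial T$ can be made regular by changing the perturbations away from $\partial T$.
\end{lemma}

\begin{proof}
Among the $\bK$-linear Fredholm operators of index zero, those with kernel $\bK^r$ form a submanifold of codimension $r^2\dim_\bR\bK$. Since $T$ is compact, there is a finite-dimensional space of $\bK$-linear operators $K$, of finite rank and with smooth values, such that $(u,K)\mapsto D_{\fp_u}+K$ is transverse to these submanifolds for small $K$. By Sard's theorem, $D_{\fp_u}+K$ is invertible for all $u$ if $K$ is small and generic. Adding the perturbation $\rho(\|x\|)K\psi$, for a cut-off function $\rho$, thus achieves (1). The set of irreducible zeros is then compact, and Observation \ref{obs:slice} with $H=1$ achieves (2). In both steps, we multiply the new perturbations by a function on $T$ which vanishes on a small collar of $\partial T$ and is positive elsewhere.
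\end{proof}

\subsection{The two invariants}

In situation (Q), a single regular datum has no irreducible zeros, because $\dim\cM=-1$. By Lemma \ref{lem:transv}, any two regular data are joined by a regular path.

\begin{definition}
In situation (Q), let $\fp_0,\fp_1$ be regular data. We define $\sw(\fp_0,\fp_1)\in\bZ/2$ as the cardinality of $\cM$, modulo $2$, for a regular path from $\fp_0$ to $\fp_1$.

In situation (R), we define $\nu(X,f)\in\bZ/2$ as the cardinality of $\cM$, modulo $2$, for a single regular datum.
\end{definition}

Both are well-defined. Indeed, data can be interpolated linearly, and Lemma \ref{lem:transv} applies to squares in situation (Q) and to intervals in situation (R). This yields a compact $1$-manifold whose boundary is the union of the two finite sets to be compared.

An orientation-preserving diffeomorphism $\phi$ of a homotopy sphere lifts to the spin structure, uniquely up to $-1\in G$. So it acts on data, and we write $\phi_*\fp$ for the result. We abbreviate the datum $(g,0,0)$ to $g$.

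\begin{proposition}\label{prop:sw}
Let $X$ be a homotopy $4$-sphere.
\begin{enumerate}
\item Each $g\in\Riem^+(X)$ is a regular datum, and $\sw(g_0,g_1)=0$ if $g_0$ and $g_1$ are isotopic.
\item For $\phi\in\Diff^+(X)$, the element $\sw(\phi):=\sw(\fp,\phi_*\fp)$ does not depend on the regular datum $\fp$, and $\phi\mapsto\sw(\phi)$ is a homomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\scal>0$, then $D$ is invertible. Integrating \eqref{eq:weitz} against $\psi$ shows that $\Phi_{g,0}$ has no irreducible zeros. So a smooth path in $\Riem^+(X)$ is regular, with $\cM=\emptyset$. This proves (1).

Concatenation of paths shows that $\sw(\fp_0,\fp_2)=\sw(\fp_0,\fp_1)+\sw(\fp_1,\fp_2)$, and it is clear that $\sw(\phi_*\fp,\phi_*\fq)=\sw(\fp,\fq)$. Hence
\[
\sw(\fp,\phi_*\fp)+\sw(\fq,\phi_*\fq)=\sw(\fp,\fq)+\sw(\phi_*\fp,\phi_*\fq)=0.
\]
Finally, $\sw(\phi\phi')=\sw(\fp,\phi'_*\fp)+\sw(\phi'_*\fp,\phi_*\phi'_*\fp)=\sw(\phi')+\sw(\phi)$.
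\end{proof}

\section{Analytical arguments}\label{sec:analysis}

\subsection{Proof of the fixed point formula}\label{sec:fixed}

By Proposition \ref{prop:sw}, Theorem \ref{thm:C} is a consequence of the following statement.

\begin{theorem}\label{thm:fixed}
Let $f$ be an admissible involution of a homotopy $4$-sphere $X$. Then $\sw(f)=\nu(X,f)$.
\end{theorem}

Fix an $f$-invariant metric $h$. We work on the full space $\cV$ of situation (Q). Let $\hat G$ be the group generated by $G$ and $\tilde f$. It contains $G$ with index two, since $\tilde f^2=-1\in G$.

The stabilizer in $\hat G$ of an irreducible point $x$ meets $G$ trivially. If it is nontrivial, then $\tilde fx=\gamma x$ for a unique $\gamma\in G$, and $\gamma^2=-1$. The square roots of $-1$ in $G$ form two conjugacy classes, namely $\{\pm i\}$ and $jS^1$. So the $G$-orbit of $x$ meets one of the two subspaces
\[
\cV^{\mathrm c}:=\{x\mid\tilde fx=ix\},\qquad \cV^I=\{x\mid\tilde fx=jx\}.
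\]
The centralizer of $j$ in $G$ is $\langle j\rangle$. Therefore:
\begin{equation}\label{eq:orbits}
\text{an irreducible $G$-orbit which meets $\cV^I$ does so in a single $\langle j\rangle$-orbit.}
\end{equation}

\begin{lemma}\label{lem:equivariant}
There is a $\hat G$-equivariant perturbation $\kappa$ such that $\fp=(h,0,\kappa)$ has the following properties.
\begin{enumerate}
\item $D_\fp$ is invertible, and the restriction of $\fp$ to the real subspaces is a regular datum.
\item The irreducible zeros of $\Phi_\fp$ form finitely many $G$-orbits, each of which contains a real point.
\item At each real irreducible zero $x$, the kernel of the derivative $d_x\Phi_\fp$ is the tangent line to the orbit, and the cokernel is one-dimensional and anti-real.
\end{enumerate}
\end{lemma}

\begin{proof}
We proceed in five steps. All perturbations are $\hat G$-equivariant. By Lemma \ref{lem:compact}, the properties achieved in one step persist if the later perturbations are small enough.

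\emph{Step 1.} Let $\cS_\pm\subset\cS$ be the $(\pm i)$-eigenspaces of $\tilde f$. They are interchanged by $j$. Hence an $\bH$-linear operator which commutes with $\tilde f$ amounts to a complex linear operator on the $(+i)$-eigenspaces, and the restriction of $D$ to $\cS_+$ has index zero. So there is an $\bH$-linear operator $K$ of finite rank, with smooth values and commuting with $\tilde f$, such that $D+K$ is invertible. We begin with the perturbation $\rho(\|x\|)K\psi$. From now on, the irreducible zeros form a compact set.

\emph{Step 2.} The space $\cV^{\mathrm c}$ is the sum of $\cS_+$ and the $f$-invariant forms, so the restriction of $\Phi_\fp$ to it has index zero. By Observation \ref{obs:slice}, we can make $0$ a regular value of this restriction. Its irreducible zeros then form a discrete set on which $S^1$ acts freely, so there are none.

\emph{Step 3.} In the same way, we make $0$ a regular value of the restriction to $\cV^I$. This achieves (1). There are now finitely many real irreducible zeros.

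\emph{Step 4.} Let $x=(a,\psi)$ be one of them. The operator $d_x\Phi_\fp$ commutes with $I$. It has index zero and its real part is invertible, so its anti-real part has index zero as well. The tangent vector $(0,i\psi)$ to the orbit is anti-real and lies in the kernel. Let $\cV^-_x$ be its orthogonal complement in the anti-real subspace. The restriction of $d_x\Phi_\fp$ to $\cV^-_x$, as a map to the anti-real subspace of $\cV'$, has index $-1$. So it becomes injective after adding a suitable, arbitrarily small operator $A$ of finite rank with smooth anti-real values.

The slice at $x$ is a ball in $x+(\cV^I\oplus\cV^-_x)$. On it, consider the map $x+y+y^-\mapsto\rho(\|y+y^-\|)Ay^-$. This map is $I$-equivariant and vanishes at real points, and we add the perturbation which extends it. Doing this for one point in each orbit achieves (3), without changing the real equation. These orbits are now isolated in the set of zeros, since the derivative along the slice is injective with closed image.

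\emph{Step 5.} The remaining irreducible zeros form a compact set on which $\hat G$ acts freely. We perturb in a neighbourhood of this set on which the action is still free, so that $0$ becomes a regular value there. As in Step 2, no zeros remain in this neighbourhood. This achieves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Let $\fp=(h,0,\kappa)$ be as in Lemma \ref{lem:equivariant}, and let $x_1,\dots,x_n$ be real representatives of the $G$-orbits of irreducible zeros. By \eqref{eq:orbits}, we have $n\equiv\nu(X,f)\pmod 2$.

Choose smooth anti-real vectors $v_r$ which span the cokernel of $d_{x_r}\Phi_\fp$. Let $\zeta_0$ be a $G$-equivariant perturbation which vanishes near the origin and satisfies $\zeta_0(x_r)=v_r$. Put
\[
\zeta:=\tfrac12\bigl(\zeta_0-\tilde f\circ\zeta_0\circ\tilde f^{-1}\bigr).
\]
Then $\tilde f\circ\zeta\circ\tilde f^{-1}=-\zeta$. Since $\tilde f^{-1}x_r=j^{-1}x_r$, we have
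\[
(\tilde f\circ\zeta_0\circ\tilde f^{-1})(x_r)=\tilde fj^{-1}v_r=Iv_r=-v_r,
\]
and therefore $\zeta(x_r)=v_r$.

Consider the path $\fp_u:=(h,0,\kappa+u\zeta)$. It satisfies $f_*\fp_u=\fp_{-u}$, and $D_{\fp_u}=D_\fp$ is invertible. The map $(u,x)\mapsto\Phi_{\fp_u}(x)$ is a submersion at $(0,x_r)$, and the kernel of its derivative is the tangent line to the orbit. So near $\{0\}\times Gx_r$, its zero set is a $1$-manifold which contains this orbit, and hence coincides with it. By Lemma \ref{lem:compact}, there is $\epsilon>0$ such that these orbits are the only irreducible zeros with $|u|\leq\epsilon$.

Thus $\fp_{\pm\epsilon}$ are regular data, and $(\fp_u)_{|u|\leq\epsilon}$ is a regular path for which $\cM$ has $n$ elements. We conclude that
\[
\sw(f)=\sw(\fp_{-\epsilon},f_*\fp_{-\epsilon})=\sw(\fp_{-\epsilon},\fp_\epsilon)\equiv n\equiv\nu(X,f).\qedhere
\]
\end{proof}

\subsection{Invariance under surgery}\label{sec:surgery}

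Let $f$ be an admissible involution of $X$. Suppose that we are given an embedding $S^1\times D^3\subset X$ on which $f(w,y)=(-w,y)$. Let $X_0$ be the complement of its interior and let $N:=\partial X_0=S^1\times S^2$. The involution extends to the result of surgery
\[
X':=X_0\cup_ND^2\times S^2
\]
by the same formula, and we denote the extension by $f'$.

The half-turn of $N$ lifts to both spin structures of $N$. Its lifts square to $-1$ exactly for the one which extends over $D^2\times S^2$. So the spin structure and $\tilde f$ extend to $X'$. The involution acts trivially on the real cohomology of $N$, $S^1\times D^3$ and $D^2\times S^2$. By the Mayer--Vietoris sequence, it also acts trivially on that of $X_0$ and $X'$. Since surgery preserves the signature, $f'$ is admissible.

\begin{theorem}\label{thm:surgery}
In this situation, $\nu(X',f')=\nu(X,f)$.
\end{theorem}

The proof is by stretching the neck. It is simpler than usual because there are no real harmonic forms on $N$. Throughout this subsection, all sections are real and $B=0$. In particular, functions are anti-invariant, and there is no need to divide by the constants.

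Let $Z$ be either $S^1\times D^3$ or $D^2\times S^2$. Give $N$ the product of the round metrics. It extends to an invariant metric of positive scalar curvature on $Z$ which is a product near the boundary: use a rotationally symmetric metric of nonnegative curvature on $D^2$, or a torpedo metric on $D^3$. Extend it also to an invariant metric on $X_0$ which is a product near the boundary. Put
\[
X_L:=X_0\cup([0,2L]\times N)\cup Z,\qquad X_\infty:=X_0\cup([0,\infty)\times N),
\]
and let $Z_\infty$ be $Z$ with an infinite cylinder attached. Let $s$ be an invariant smooth function on $X_L$ or $X_\infty$ which is constant on $X_0$ and on $Z$, and differs from the neck coordinate by a bounded amount. Its derivatives can be bounded independently of $L$.

On $X_\infty$, we use \emph{local} perturbations. These are finite sums of perturbations $P\circ\pi$, where $\pi$ is the $L^2$-projection onto a finite-dimensional $j$-invariant space spanned by compactly supported smooth forms and spinors, and $P$ is a compactly supported map to a finite-dimensional space of compactly supported smooth sections. A local perturbation $\kappa$ is also defined on $X_L$ for large $L$. We write $\Phi_L$ for the perturbed monopole map on $X_L$, including the case $L=\infty$.

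Finally, choose invariant cut-off functions $\varphi_1,\varphi_2$ on $X_L$, whose derivatives are $O(1/L)$, such that
\begin{itemize}
\item $\varphi_1=1$ where $s\leq5L/4$, and $\varphi_1=0$ where $s\geq3L/2$;
\item $\varphi_2=0$ where $s\leq L/2$, and $\varphi_2=1$ where $s\geq3L/4$.
\end{itemize}

\begin{lemma}\label{lem:linear}\mbox{}
\begin{enumerate}
\item On $X_\infty$ and $Z_\infty$, the operator $d^*+d^+:L^2_k\to L^2_{k-1}$ is invertible. The operator $D$ is invertible on $Z_\infty$, and Fredholm of index zero on $X_\infty$.
\item On $X_L$, the inverse of $d^*+d^+$ is bounded independently of large $L$.
\item If $x$ is a configuration on $X_\infty$ and $d_x\Phi_\infty$ is invertible, then $d_{\varphi_1x}\Phi_L$ is invertible for large $L$, with uniformly bounded inverse.
\end{enumerate}
\end{lemma}

\begin{proof}
Along the cylinder, both operators have the form $\partial_s+A$, up to bundle isomorphisms, with $A$ self-adjoint and elliptic on $N$. The kernel of $A$ consists of anti-invariant harmonic forms or of harmonic spinors, respectively, and so it is zero. Therefore the operators are Fredholm on $X_\infty$ and $Z_\infty$ \cite[\S3.2]{Don}. The kernel and cokernel of $d^*+d^+$ consist of anti-invariant $L^2$-harmonic forms. These inject into the anti-invariant cohomology \cite[Proposition 4.9]{APS}, which is zero. The operator $D$ is invertible on $Z_\infty$ because the scalar curvature is uniformly positive. By additivity of the index \cite[\S3.3]{Don}, its index on $X_\infty$ equals that on $X_L$, which is zero. This proves (1).

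In (2) and (3), we have invertible operators $A_X$ on $X_\infty$ and $A_Z$ on $Z_\infty$, and an operator $A_L$ of index zero on $X_L$. Let $\chi_1+\chi_2=1$ be an invariant partition of unity, with uniformly bounded derivatives, such that $\chi_1=1$ for $s\leq L$ and $\chi_2=1$ for $s\geq L+1$. The operator
\[
R:=\varphi_1A_X^{-1}\chi_1+\varphi_2A_Z^{-1}\chi_2
\]
is uniformly bounded. The error $A_LR-1$ consists of terms which contain $d\varphi_1$ or $d\varphi_2$, and of terms which contain the restriction of $x$ to $\{s\geq L/2\}$. The local perturbation causes no error, since $\varphi_1=1$ and $\varphi_2=0$ on the supports of the sections involved. Hence $\|A_LR-1\|\to0$. So $A_L$ has a uniformly bounded right inverse, which is an inverse because the index is zero.
\end{proof}

\begin{lemma}\label{lem:decay}
For each local perturbation, there are $C,\delta>0$ such that each zero $x$ of $\Phi_L$ satisfies $\|e^{\delta s}x\|_{L^2_6}\leq C$, for all large $L\leq\infty$. The constants are uniform on bounded subsets of finite-dimensional spaces of local perturbations.
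\end{lemma}

\begin{proof}
Let $x=(a,\psi)$ and $m=\sup|\psi|$. Choose $s_0$ such that the region $\{s\geq s_0\}$ lies outside $X_0$ and misses the supports of the values of $\kappa$. By \eqref{eq:pointwise}, we have $(\Delta+\frac12\scal)|\psi|^2\leq0$ on this region. The scalar curvature is uniformly positive there, so $(\Delta+\frac12\scal)e^{-4\delta s}\geq0$ for small $\delta$. The maximum principle gives
\[
|\psi|\leq Cm\,e^{-2\delta s}.
\]
For $L=\infty$, we use here that $\psi$ tends to zero at infinity.

Conjugation by $e^{\delta s}$ changes $d^*+d^+$ by an operator of norm $O(\delta)$. So for small $\delta$, Lemma \ref{lem:linear} yields $\|e^{\delta s}a\|_{L^2}\leq C(1+m^2)$. Interior elliptic estimates then show that $\|a\|_{C^0}\leq C(1+m^2)$, and \eqref{eq:max} bounds $m$. We obtain uniform bounds for $\|x\|_{C^0}$ and $\|e^{\delta s}x\|_{L^2}$, and local bootstrapping bounds all derivatives of $x$.

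On $\{s\geq s_0\}$, we may now regard the equation as a homogeneous linear elliptic equation for $x$ with uniformly smooth coefficients. Summing the interior estimates over pieces of unit length, with weights, proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surgery}]
By Lemma \ref{lem:decay}, the zero set of $\Phi_\infty$ is compact. The proof of Lemma \ref{lem:transv}, for $n=0$, can be carried out on $X_\infty$ with local perturbations. In the first step, choose $\pi$ injective on $\ker D$, and choose $K$ to factor through $\pi$ and to have compactly supported values. In the second step, choose $\pi$ such that $\pi(x)$ has a nonzero spinor component for each irreducible zero $x$. Then $\langle j\rangle$ acts freely on the orbit of $\pi(x)$, so that $P(\pi(x))$ can be any compactly supported smooth section.

We obtain a local perturbation, independent of $Z$, for which $\Phi_\infty$ has finitely many zeros $x_0=0,x_1,\dots,x_n$, with invertible derivative at each of them.

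We have $\|\Phi_L(\varphi_1x_r)\|\to0$ as $L\to\infty$, and the second derivative of $\Phi_L$ is uniformly bounded. By Lemma \ref{lem:linear}(3) and the inverse function theorem, there is $\epsilon>0$ such that, for large $L$, the $\epsilon$-balls around the points $\varphi_1x_r$ are disjoint and each contains exactly one zero of $\Phi_L$. The derivative at this zero is invertible.

There are no other zeros when $L$ is large. Indeed, let $y_L$ be zeros of $\Phi_L$ for a sequence $L\to\infty$. By Lemma \ref{lem:decay} and Rellich's lemma, a subsequence of $\varphi_1y_L$ converges in $L^2_5(X_\infty)$ to some $x_r$, and $\|y_L-\varphi_1x_r\|_{L^2_5}\to0$ along it.

Hence the datum on $X_L$ is regular, and its irreducible zeros are in $j$-equivariant bijection with $x_1,\dots,x_n$. So $\nu(X_L)\equiv n/4$ for both choices of $Z$. These choices give $X$ and $X'$.
\end{proof}

\subsection{A computation on a product}\label{sec:product}

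Let $Y$ be the Brieskorn homology sphere $\Sigma(2,3,7)$, with either orientation. The centre of $\pi_1(Y)$ is infinite cyclic, generated by a regular Seifert fibre. A \emph{Seifert metric} on $Y$ is one of the form $\eta^2+\mathrm{pr}^*g_0$, where $g_0$ is a metric of constant curvature on the base orbifold and $\eta$ is a connection form of constant curvature. Clifford multiplication by $\eta$ splits the spinor bundle of $Y$ into two complex line bundles, its $(\pm i)$-eigenbundles.

\begin{theorem}[Mrowka--Ozsv\'ath--Yu \cite{MOY}]\label{thm:MOY}
For a Seifert metric on $Y$, there is $c\in\bR$ such that the three-dimensional Seiberg--Witten equations, formed with the operator $D_Y+c$ in place of the Dirac operator $D_Y$, have the following properties.
\begin{enumerate}
\item The operator $D_Y+c$ is invertible.
\item There are exactly two gauge equivalence classes of irreducible solutions, and they are nondegenerate.
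\item The spinor of one of them is a section of one eigenbundle of $\eta$, and the spinor of the other is a section of the other eigenbundle.
\end{enumerate}
\end{theorem}

The constant $c$ accounts for the connection used in \cite{MOY}, which is not the Levi-Civita connection. The irreducible solutions are described there as two copies of the space of effective orbifold divisors whose degree is less than half of the canonical degree. For $\Sigma(2,3,7)$, the canonical degree is $1/42$, and only the empty divisor occurs. See also \cite[\S3.8]{Man}.

Let $\sigma$ be an orientation-preserving smooth involution of $Y$ which has a fixed point. At such a point it is a rotation by $\pi$, so its lifts to the spin structure satisfy $\tilde\sigma^2=-1$. Give $X:=Y\times\bR/\bZ$ the spin structure pulled back from $Y$, and put
\[
F(y,t):=(\sigma(y),t+\tfrac12).
\]
The lift $\tilde F$ induced by $\tilde\sigma$ has square $-1$. Also, $F$ acts trivially on cohomology and $X$ has signature zero. So $F$ is admissible.

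\begin{proposition}\label{prop:product}
If $\sigma$ inverts the centre of $\pi_1(Y)$, then $\nu(Y\times\bR/\bZ,F)=1$.
\end{proposition}

\begin{proof}
By a theorem of Meeks and Scott \cite{MS}, a finite group acting smoothly on $Y$ preserves some $\widetilde{SL}_2(\bR)$-structure. So $\sigma$ is an isometry of a Seifert metric, and $\sigma^*\eta=\pm\eta$. The hypothesis forces $\sigma^*\eta=-\eta$.

Since $H^1(Y)=0$, Theorem \ref{thm:MOY} says that the irreducible solutions on $Y$ in Coulomb gauge form two circles. Both $j$ and $\tilde\sigma$ interchange the eigenbundles of $\eta$: the first is antilinear and commutes with Clifford multiplication by $\eta$, and the second is linear and anticommutes with it. So the two circles form a single orbit $Gx_0$, and $\tilde\sigma x_0=\gamma x_0$ with $\gamma\in jS^1$. As $\gamma$ is conjugate to $j$, the orbit contains points $x$ with $\tilde\sigma x=jx$. By \eqref{eq:orbits}, these form a single $\langle j\rangle$-orbit.

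On $X$, we use the product metric and $\kappa=0$. We choose $B$ to be the constant multiple of Clifford multiplication by $dt$ for which $D+B$ is identified with $\partial_t+D_Y+c$. This datum is invariant under $\tilde F$, and $D+B$ is invertible by Theorem \ref{thm:MOY}(1). On configurations pulled back from $Y$, the map $\tilde F$ acts as $\tilde\sigma$. So we have found one $\langle j\rangle$-orbit of real irreducible zeros. It remains to show that there are no others, and that the datum is regular.

Let $(a,\psi)$ be a real irreducible zero. Its lift to $Y\times\bR$, put into temporal gauge, is a gradient trajectory of the Chern--Simons--Dirac functional \cite[\S4]{KM}, and is periodic up to gauge. The functional is gauge invariant because $H^1(Y)=0$, so the trajectory is constant. Thus $(a,\psi)$ is obtained from a point of $Gx_0$ by a gauge transformation $\omega:Y\times\bR\to S^1$. It is periodic, because irreducible configurations have trivial stabilizer. Both configurations are in Coulomb gauge on $X$, so $\omega$ is harmonic, that is, $\omega=e^{i\theta+2\pi int}$. The harmonic part of $a$ is then $\pm2\pi in\,dt$. Since $F^*a=-a$ and $F^*dt=dt$, we get $n=0$. So $(a,\psi)\in Gx_0$.

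Finally, let $x=(a,\psi)$ be one of these zeros, and let $v$ be a real vector in the kernel of the derivative at $x$. Write $v=v'+(-d\xi,\xi\psi)$, where $\xi:X\to i\bR$ and $v'$ is $L^2$-orthogonal to all infinitesimal gauge transformations. Then $(\partial_t+\hat H)v'=0$, where $\hat H$ is the extended Hessian at $x$ \cite[\S\S12, 14]{KM}. This operator is self-adjoint, and it is invertible by Theorem \ref{thm:MOY}(2). As $v'$ is periodic, $v'=0$. The Coulomb condition on $v$ now shows that $\xi$ is constant. But $(0,i\psi)$ is anti-real, so $v=0$. Since the index is zero, the datum is regular.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{Construction of the involution}\label{sec:construction}

Realize the Borromean rings as the three ellipses
\[
B_r=\{x\in\bR^3\mid x_r=0,\ x_{r+1}^2+x_{r+2}^2/4=1\},\qquad r\in\bZ/3.
\]
Let $Y$ be the result of surgery on $B_1,B_2,B_3$ with coefficients $+1,+1,-1$. We use the following classical facts, obtained by blowing down; see \cite[\S5]{GS} and \cite{Mos}.
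\begin{itemize}
\item The surgeries on $B_2$ and $B_3$, whose signs differ, give $S^3$ and turn $B_1$ into the figure-eight knot $k$.
\item The surgeries on $B_1$ and $B_2$, whose signs agree, give $S^3$ and turn $B_3$ into a trefoil. The manifold $Y$ is $\pm\Sigma(2,3,7)$, and the core of the solid torus which replaces $B_3$ is a singular fibre.
\end{itemize}
All linking numbers are zero, so blowing down does not change the framings.

Let $\sigma$ be the rotation by $\pi$ about the $x_1$-axis. It preserves each ring. The axis meets $B_2$ and $B_3$ in two points each, and $\sigma$ acts as $-1$ on the boundary tori of their tubular neighbourhoods. It therefore extends over the corresponding surgery solid tori, reversing their cores.

Let $E$ be the exterior of $k$, with meridian $\mu$ and longitude $\lambda$. We can represent $\lambda$ by a parallel copy of $B_1$ in the plane $x_1=0$. So $\sigma$ acts on $\partial E$ as translation by $\lambda/2$. Write
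\[
Y=E\cup(D^2\times\bR/\bZ),
\]
with coordinates $(z,y)$ on the solid torus such that the boundary circles in the two directions are $\mu+\lambda$ and $\lambda$. Then $\sigma$ extends to $Y$ by $\sigma(z,y)=(z,y+\frac12)$.

The involution $\sigma$ of $Y$ preserves the orientation and has fixed points. It reverses a singular fibre, and a power of this fibre generates the centre of $\pi_1(Y)$. So $\sigma$ inverts the centre, and Proposition \ref{prop:product} applies to $X=Y\times\bR/\bZ$ and $F$.

On $D^2\times\bR/\bZ\times\bR/\bZ\subset X$, use the coordinates $(z,t,w)$, where $w:=y-t$. In these,
\[
F(z,t,w)=(z,t+\tfrac12,w).
\]
The circle $\{z=0,\ w=0\}$ has an invariant tubular neighbourhood $S^1\times D^3$, with $t$ as the coordinate on $S^1$ and $(z,w)$ as those on $D^3$. This is the situation of Section \ref{sec:surgery}. Let $(X',f')$ be the result of the surgery. Since $F$ is free, the fixed set of $f'$ is the sphere $\{0\}\times S^2$. Theorem \ref{thm:surgery} and Proposition \ref{prop:product} show that
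\begin{equation}\label{eq:nu}
\nu(X',f')=1.
\end{equation}

\subsection{Recognizing the four-sphere}

We recall Litherland's roll-spun knots \cite{Lit}. Let $\varrho$ be the diffeomorphism of $S^3$ which is supported in a collar $\partial E\times[0,1]\subset E$, where it translates the torus at height $r$ by $r\lambda$. The mapping torus of $\varrho^n$ contains the torus $k\times S^1$. Surgery on a circle $\{*\}\times S^1$ with $*\in k$, with the product framing, turns the mapping torus into $S^4$ and the torus into a $2$-sphere. This is the \emph{$n$-roll spin} of $k$.

The \emph{Gluck twist} on a $2$-sphere with tubular neighbourhood $D^2\times S^2$ is obtained by cutting out the neighbourhood and gluing it back by the map of $S^1\times S^2$ which rotates $\{e^{i\theta}\}\times S^2$ about an axis by the angle $\theta$.

\begin{theorem}[Naylor--Schwartz \cite{NS}]\label{thm:NS}
If a knot in $S^3$ has unknotting number one, then for all integers $m$ and $n$, the Gluck twist on its $m$-twist $n$-roll spin is diffeomorphic to $S^4$.
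\end{theorem}

We only need $m=0$ and $n=\pm1$. The figure-eight knot has unknotting number one.

\begin{proposition}\label{prop:standard}
The manifold $X'$ is diffeomorphic to $S^4$.
\end{proposition}

\begin{proof}
We use the description of spun knots by gluing along a $3$-torus, as in \cite{Plo}. Let $P$ be the result of surgery on $D^2\times S^1\times S^1$ along the circle $\{0\}\times S^1\times\{*\}$, with the product framing. Let $S\subset P$ be the $2$-sphere which the surgery produces from the core torus $\{0\}\times S^1\times S^1$. For a basis $(\alpha_1,\alpha_2,\alpha_3)$ of $H_1(\partial E\times S^1)$, put
\[
M(\alpha_1,\alpha_2,\alpha_3):=(E\times S^1)\cup P,
\]
glued by a linear map which takes the three coordinate circles of $\partial P=T^3$ to $\alpha_1,\alpha_2,\alpha_3$. Let $\tau$ be the class of the factor $S^1$ of $E\times S^1$. We make four observations.

(i) In the coordinates $(z,t,w)$, the three coordinate circles are $\mu+\lambda$, $\lambda+\tau$ and $\lambda$. So
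\[
X'=M(\mu+\lambda,\ \lambda+\tau,\ \lambda).
\]

(ii) Let $\vartheta:E\to\bR/\bZ$ be a smooth map which restricts to the meridional coordinate on $\partial E$. The diffeomorphism $(e,t)\mapsto(e,t+\vartheta(e))$ of $E\times S^1$ is linear on the boundary. It takes $\mu$ to $\mu+\tau$ and fixes $\lambda$ and $\tau$. So
\[
X'\cong M(\mu+\lambda+\tau,\ \lambda+\tau,\ \lambda).
\]

(iii) The restriction of $\varrho$ to $E$ is isotopic to the identity, by an isotopy which translates $\partial E$ once along $\lambda$. This identifies the mapping torus of $\varrho^n|_E$ with $E\times S^1$, and takes a circle $\{*\}\times S^1$ in its boundary to $\tau\pm n\lambda$. So $M(\mu,\lambda+\tau,\lambda)=S^4$, and $S$ is the $(\pm1)$-roll spin of $k$.

(iv) The Gluck twist on $S\subset M(\alpha_1,\alpha_2,\alpha_3)$ is $M(\alpha_1+\alpha_2,\alpha_2,\alpha_3)$. To see this, note that the argument of the $D^2$-coordinate extends to a map $\chi:P\setminus S\to S^1$. Rotation of the middle factor of $D^2\times S^1\times S^1$ extends to a circle action on $P$, which preserves $\chi$ and rotates $S$ about an axis. The diffeomorphism $p\mapsto\chi(p)\cdot p$ of $P\setminus S$ restricts to the Gluck map on the boundary of an invariant tubular neighbourhood of $S$. On $\partial P$, it is the linear map which adds the second coordinate circle to the first and fixes the other two. Hence regluing the neighbourhood of $S$ by the Gluck map, or by its inverse, which has the same effect, is equivalent to regluing $P$ by this linear map.

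By (ii), (iii) and (iv), $X'$ is the Gluck twist on the $(\pm1)$-roll spin of the figure-eight knot. Theorem \ref{thm:NS} completes the proof.
\end{proof}

\subsection{Conclusion of the argument}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose a diffeomorphism $X'\cong S^4$ by Proposition \ref{prop:standard}, and let $f$ be the involution of $S^4$ which corresponds to $f'$. By Theorem \ref{thm:fixed} and \eqref{eq:nu}, we have $\sw(f)=1$. For each $g\in\Riem^+(S^4)$, Proposition \ref{prop:sw} now shows that $\sw(g,f^*g)=1$, and hence that $g$ and $f^*g$ are not isotopic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The metrics $g_\circ$ and $f^*g_\circ$ have constant curvature $1$ and are not isotopic. This gives (2) and half of (1).

The twisted sphere $D^5\cup_fD^5$ is diffeomorphic to $S^5$ \cite[\S9]{Mil}. By the disc theorem, $f$ therefore extends to a diffeomorphism of $D^5$ which is the identity near the origin. Equivalently, there is a diffeomorphism of $S^4\times[0,1]$ which is the identity near one end and $f\times\mathrm{id}$ near the other. Pulling back $g_\circ+dt^2$ gives a concordance from $g_\circ$ to $f^*g_\circ$.

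For (3), consider the homomorphism $\sw:\Diff^+(S^4)\to\bZ/2$ of Proposition \ref{prop:sw}. If $\phi$ is isotopic to the identity, then $\phi_*g_\circ$ is isotopic to $g_\circ$, and $\sw(\phi)=0$. So $\sw$ factors through $\pi_0(\Diff^+(S^4))$. It is split by $f$, which has order two and satisfies $\sw(f)=1$.
\end{proof}

\end{document}
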